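# Minimal submanifolds determine the linear isoperimetric constant in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N$ be a compact Riemannian manifold with boundary, and let $2\le k<\dim N$. We prove that if $|M|\le c|\partial M|$ for all smooth immersed minimal $k$-submanifolds of $N$, then $|V|\le c|\delta V|$ for all $k$-varifolds, with the same constant. White obtained such an implication for hypersurfaces in mean-convex manifolds, without control of the constant. Our proof shows that every varifold of finite first variation is a limit of weighted minimal submanifolds whose weighted boundary areas converge to its total first variation. We also settle codimension two, the remaining case of White's question on stationary integral varifolds.

## 1. Introduction

Let $N$ be a compact smooth Riemannian $m$-manifold with smooth, possibly empty, boundary. A *submanifold* is a compact smoothly immersed manifold with boundary, not necessarily connected. Areas are counted with multiplicity, and *minimal* means $H=0$.

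A $k$-varifold is a finite measure $V$ on the bundle $G$ of unoriented tangent $k$-planes of $N$. We write $|V|$ for its mass and set
$$\delta V(X)=\int\operatorname{div}_SX\,dV(x,S),\qquad |\delta V|=\sup_{|X|\le1}\delta V(X).$$
Here $X$ is a smooth vector field, with no boundary condition. The varifold is *stationary* if $\delta V=0$. The varifold $\mathbf v(M)$ of a submanifold satisfies $|\delta\mathbf v(M)|\le|\partial M|+\int_M|H|$.

Consider the following statements, for $0<c<\infty$. Each implies the one before it.

1. $|M|\le c\,|\partial M|$ for every minimal $k$-submanifold in the interior of $N$.
2. $|M|\le c\,(|\partial M|+\int_M|H|)$ for every $k$-submanifold of $N$.
3. $|V|\le c\,|\delta V|$ for every $k$-varifold in $N$.

### Previous results

White [W, Theorem 2.3] proved that (3) holds for some $c$ if and only if $N$ contains no nonzero stationary $k$-varifold. For submanifolds this gives a sufficient condition only.

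His main theorem [W, Theorem 2.1] gives a necessary and sufficient condition when $k=m-1$ and $N$ is connected with nonempty mean-convex boundary. In that case the following are equivalent:

- $N$ contains no closed minimal hypersurface;
- minimal hypersurfaces satisfy some bound $|M|\le\phi(|\partial M|)$;
- (2) holds for some $c$;
- (3) holds for some $c$.

For $m\ge8$, singular hypersurfaces must be allowed. The proof does not bound the constant in (3) by the constant in (1).

White asked [W, Remark 2.8] whether a compact $k$-convex manifold containing a nonzero stationary $k$-varifold must contain an integral one. Bangert and Röttgen [BR] gave counterexamples in codimension at least three. These are based on a strictly convex $4$-ball with a complete geodesic but no closed geodesic. They left codimension two open, and stated their belief that such a metric exists on the $3$-ball. I know of no later progress on these questions. The sharp results in [B, Sa, T] concern a different problem, the scale-invariant Euclidean inequality.

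### New results

**Theorem A.** *Let $2\le k<m$. For each fixed $c$, statements (1), (2) and (3) are equivalent to one another and to:*

4. *For every $c'>c$ there is a smooth vector field $X$ with $|X|\le c'$ and $\operatorname{div}_SX\ge1$ on all of $G$.*

*In particular, the smooth minimal $k$-submanifolds of $N$ satisfy a linear isoperimetric inequality if and only if $N$ contains no nonzero stationary $k$-varifold.*

Thus the equivalence of the linear inequalities in White's main theorem holds in every codimension, without convexity, without singular submanifolds, and with no loss in the constant. It follows from an approximation theorem.

**Theorem B.** *Let $2\le k<m$, and let $V$ be a $k$-varifold in $N$ with $|\delta V|<\infty$. There are smooth minimal $k$-submanifolds $M_j$ in the interior of $N$ and numbers $\theta_j>0$ such that*
$$\theta_j\mathbf v(M_j)\to V,\qquad \theta_j|\partial M_j|\to|\delta V|.$$

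The assumption $k\ge2$ is necessary. Three meridians meeting at $120^\circ$ in the unit $2$-sphere form a stationary $1$-varifold. A thin neighbourhood of them contains no great circle, so it satisfies (1) with $c=\pi$.

The last theorem shows that the stationary varifolds in Theorem A cannot be replaced by closed minimal varieties in any codimension greater than one.

**Theorem C.** *Let $k\ge1$ and $m\ge k+2$. The closed $m$-ball has a smooth metric with strictly convex boundary and exactly one stationary $k$-varifold of mass one. The weight of this varifold is a smooth measure on a $(k+1)$-torus. In particular, there is no nonzero stationary rectifiable $k$-varifold.*

The case $m=k+2$ completes the answer to White's question. For $(k,m)=(1,3)$, the construction gives the $3$-ball predicted in [BR].

The submanifolds in Theorem B are immersed, and I do not claim that they can be embedded. Nor do I claim that a nonlinear bound $|M|\le\phi(|\partial M|)$ implies (1) in general.

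### Method

We smooth $V$ (§3) and assign a trace-free second fundamental form to each plane (§4). We then glue many small, almost minimal cubes along their faces and remove thin tubes around the codimension-two skeleton (§5). The tubes have negligible boundary area. They are nevertheless thick enough to control the Dirichlet problem, which lets us perturb to an exactly minimal submanifold. This is the "crushed ice" effect [RT].

Surfaces with a prescribed distribution of tangent planes, but with no minimality condition, are constructed in [BI, RZ, DLY].

## 2. Preliminaries and proof of Theorem A

*Proof of Theorem A, assuming Theorem B.* Assume (1), and let $|\delta V|<\infty$. Then
$$|V|=\lim\theta_j|M_j|\le c\lim\theta_j|\partial M_j|=c|\delta V|.$$
So (1)–(3) are equivalent. Integrating (4) gives (3).

The converse is a duality argument in the style of [Su]. If (4) fails for $c'$, the convex set $\{\operatorname{div}_SX:|X|\le c'\}\subset C(G)$ misses the open convex set of functions that are everywhere greater than $1$. Hahn–Banach gives a probability measure $V$ with $c'|\delta V|\le1$, contradicting (3). The last assertion follows from [W, Theorem 2.3]. ∎

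In §§2–6 we assume $2\le k<m$. Regard $N$ as a domain in a closed Riemannian manifold $\bar N$, isometrically embedded in some $\mathbb R^L$. Let $\mathcal F\subset\mathbb R^L\times(\mathbb R^L)^k$ be the bundle of orthonormal $k$-frames $(x,e)=(x,e_1,\dots,e_k)$ of $\bar N$. On both $\mathcal F$ and $G$, let $\omega$ denote Riemannian volume times the invariant probability measure on the fibres. Let $P_S$ be orthogonal projection onto $S$.

Call a pair $(V,b)$ *attainable* if it is a limit of pairs $(\theta\mathbf v(M),b')$, where $\theta>0$, $M$ is minimal in $\operatorname{int}N$, and $b'\ge\theta|\partial M|$. Weak convergence of varifolds is metrizable, so the attainable pairs form a closed cone. Since $|\delta V|$ is lower semicontinuous, Theorem B amounts to the attainability of $(V,|\delta V|)$.

**Lemma 2.1.** *Let $W$ be a $k$-manifold without boundary, minimally immersed in $\bar N$. Let $0\le u\in C_c^\infty(W)$, with support mapped into $\operatorname{int}N$. Then the varifold of $W$ weighted by $u$, paired with $\int_W|\nabla u|$, is attainable.*

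*Proof.* For $l\ge1$, choose a regular value $s_l\in(\frac{l-1}n,\frac ln)$ at which the area of $\{u=s\}$ is at most its mean over that interval. Let $M_n$ be the disjoint union of the sets $\{u\ge s_l\}$. The coarea formula gives $|\partial M_n|/n\le\int|\nabla u|$. Also $n^{-1}\sum_l1_{\{u\ge s_l\}}\to u$ uniformly. ∎

## 3. Smoothing without increasing the first variation

**Lemma 3.1.** *Let $|\delta V|<\infty$. There are smooth functions $w_j\ge0$ on $G$, compactly supported over $\operatorname{int}N$, such that $\{w_j>0\}$ is a union of fibres, $w_j\omega\to V$, and $\limsup|\delta(w_j\omega)|\le|\delta V|$.*

*Proof.* **Smoothing in space.** Choose a vector field $\xi_0$ pointing strictly inward along $\partial N$. Choose fields $\xi_1,\dots,\xi_q$ spanning every tangent space, so small that $\xi_0+\sum z_a\xi_a$ points strictly inward for all $z$ in the unit ball $B\subset\mathbb R^q$. Let $\varphi=\varphi_{\varepsilon,z}$ be the time-$\varepsilon$ flow of this field. Fix a probability density $\kappa\in C_c^\infty(B)$ and put
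$$V_\varepsilon=\int\varphi_\#V\,\kappa(z)\,dz.$$
Here $\varphi_\#$ is the varifold pushforward, which includes the tangential Jacobian $J_S\varphi$. Then $V_\varepsilon$ is compactly supported over $\operatorname{int}N$, and $V_\varepsilon\to V$. We claim that
$$\limsup_{\varepsilon\to0}|\delta V_\varepsilon|\le|\delta V|.\tag{3.1}$$

Let $|X|\le1$; all estimates below are uniform in $X$. Let $X^z$ be the vector field dual to the one-form $\varphi^*(X^\flat)$. Then $|X^z|\le1+C\varepsilon$, and
$$\varepsilon\Big|\int\nabla X^z(y)\,\vartheta(z)\,dz\Big|\le C\|\vartheta\|_{C^1}\qquad(\vartheta\in C_c^1(B)).\tag{3.2}$$
Indeed, in coordinates, $\nabla X^z(y)$ is a bounded term plus a combination, with smooth coefficients, of first derivatives of $X$ at $\varphi(y)$. The map $\varepsilon^{-1}\partial_z\varphi(y)$ extends smoothly to $\varepsilon=0$ and is surjective there. So $\varepsilon$ times each such derivative is a combination of $z$-derivatives of $X(\varphi(y))$, with coefficients smooth in $(y,z,\varepsilon)$. Integration by parts gives (3.2).

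The Levi-Civita connections of $g$ and $\varphi^*g$ differ by $O(\varepsilon)$. Hence
$$J_S\varphi\;(\operatorname{div}_{d\varphi(S)}X)\circ\varphi=\operatorname{tr}\big((P_S+\varepsilon R)\nabla X^z\big)+O(\varepsilon).$$
Here $P_S+\varepsilon R$ is $J_S\varphi$ times the inverse of $(\varphi^*g)|_S$, regarded as an endomorphism of $S$ and extended by zero on $S^\perp$. The endomorphism $R$ has range in $S$, is smooth up to $\varepsilon=0$, and is affine in $z$ there.

Write $R=\sum_{a=0}^qz_aR_a(y,S)+O(\varepsilon)$ with $z_0=1$, and set $X_a=\int X^zz_a\kappa\,dz$. Applying (3.2) to the remainder gives
$$\delta V_\varepsilon(X)=\delta V(X_0)+\varepsilon\sum_a\int\operatorname{tr}(R_a\nabla X_a)\,dV+O(\varepsilon).\tag{3.3}$$
Moreover, $|X_0|\le1+C\varepsilon$ and $|X_a|+\varepsilon|\nabla X_a|\le C$.

Disintegrate $V=V_y\,d\mu(y)$ with probability measures $V_y$. Put $T=\int P_S\,dV_y$ and $\bar R_a=\int R_a\,dV_y$. The range of $T(y)$ contains $V_y$-almost every $S$. Thus $\bar R_a=T\Theta'$ for a measurable endomorphism field $\Theta'$. By truncation and approximation, for any $\tau>0$ there is a smooth $\Theta$ with $\int|\bar R_a-T\Theta|\,d\mu\le\tau$. Now
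$$\int\operatorname{tr}(T\Theta\nabla X_a)\,d\mu=\delta V(\Theta X_a)+O(\|\Theta\|_{C^1})$$
is bounded independently of $\varepsilon$ and $X$. The middle term on the right of (3.3) is therefore at most $C\tau+C_\tau\varepsilon$ in absolute value. This proves (3.1).

**Smoothing in the fibres.** Fix a small $\varepsilon$. Each map $z\mapsto\varphi_{\varepsilon,z}(y)$ is a submersion, so it pushes smooth compactly supported densities to smooth densities, smoothly in parameters. Hence $V_\varepsilon=\nu_x\,dx$, where the integral of a smooth function against $\nu_x$ depends smoothly on $x$ and on any parameters. Put
$$w(x,S)=\int K_\tau(S,S')\,d\nu_x(S'),\qquad K_\tau=c_\tau e^{-|P_S-P_{S'}|^2/\tau},$$
with $\int K_\tau\,dS=1$. Then $w$ is smooth, $\{w>0\}$ is a union of fibres, and $w\omega\to V_\varepsilon$ as $\tau\to0$.

By invariance under the stabilizer of $S'$, we have $\int P_SK_\tau(S,S')\,dS=a_\tau P_{S'}+b_\tau I$, where $a_\tau\to1$ and $b_\tau\to0$. The mass $h(x)$ of $\nu_x$ is smooth and compactly supported in $\operatorname{int}N$. Therefore
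$$|\delta(w\omega)|\le|a_\tau||\delta V_\varepsilon|+|b_\tau|\int|\nabla h|.$$
Let $\tau\to0$ and then $\varepsilon\to0$. ∎

## 4. Choosing second fundamental forms

A *shape field* $A$ assigns smoothly to each $(x,S)\in G$ a symmetric trace-free bilinear map $S\times S\to S^\perp$. We require compact support over $\operatorname{int}N$, and extend $A$ by zero over $\bar N$. It determines vector fields $Z_1,\dots,Z_k$ on $\mathcal F$ by
$$Z_i:\qquad\dot x=e_i,\qquad\frac{\nabla e_j}{dt}=A(e_i,e_j).$$
When $A=0$ these generate the frame flows, which preserve $\omega$.

Let $w$ be a smooth function on $G$. The functions $\operatorname{div}_\omega(wZ_i)$ transform as the components of a vector under a change of frame. They therefore define a section
$$\mathcal D(w,A)(x,S)=\sum_i\operatorname{div}_\omega(wZ_i)\,e_i\in S.$$

**Proposition 4.1.** *If $w$ is one of the functions in Lemma 3.1, then $\inf_A\int|\mathcal D(w,A)|\,d\omega\le|\delta(w\omega)|$.*

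For a section $Y(x,S)\in S$, let $d^vY$ be its derivative along the fibre, whose tangent space is $\operatorname{Hom}(S,S^\perp)$. Put
$$L_AY=\sum_i\big\langle d^vY\big(A(e_i,\cdot)\big),e_i\big\rangle.$$
Since $A(e_i,e_i)\perp Y$, integration by parts gives
$$\int\langle\mathcal D(w,A)-\mathcal D(w,0),Y\rangle\,d\omega=-\int L_{wA}Y\,d\omega.\tag{4.1}$$
Similarly, for a vector field $X$ on $N$,
$$\int\langle\mathcal D(w,0),P_SX\rangle\,d\omega=-\delta(w\omega)(X).\tag{4.2}$$

**Lemma 4.2.** *Let $Y(S)\in S$ be a bounded measurable section over the Grassmannian of $k$-planes in $\mathbb R^m$. Suppose that $\int L_AY\,dS=0$, in the distributional sense, for all smooth symmetric trace-free $A$. Then $Y(S)=P_SX$ almost everywhere, for some $X\in\mathbb R^m$.*

*Proof.* The space of solutions is $O(m)$-invariant, and the sections $P_SX$ form a finite-dimensional space. By convolution on $O(m)$ we may therefore assume that $Y$ is smooth. Then $L_AY=0$ pointwise.

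Fix a $(k+1)$-dimensional subspace $E$. On its unit sphere, $y(n)=Y(E\cap n^\perp)$ is a tangent vector field with $y(-n)=y(n)$. Take $A=a\otimes n$, with $a$ symmetric and trace-free. The variation $A(e_i,\cdot)$ of the plane corresponds to $\dot n=-\sum_ja_{ij}e_j$. Hence $\sum a_{ij}\langle\nabla_{e_j}y,e_i\rangle=0$, which says that $y$ is conformal.

Since $k\ge2$, every conformal vector field on the sphere has the form $X_E-\langle X_E,n\rangle n+Bn$ with $B$ skew. Evenness forces $B=0$. So $Y(S)=P_SX_E$ for all $S\subset E$.

Any two $k$-planes containing a vector $v$ are joined by a chain of such planes in which consecutive members lie in a common $E$. Thus $\langle Y(S),v\rangle$ is independent of the choice of $S\ni v$. As a function of $v$, it is linear on each $k$-plane. Since $k\ge2$, it is linear on $\mathbb R^m$. ∎

*Proof of Proposition 4.1.* Work over $G_0=\{w>0\}$, outside which $\mathcal D(w,A)=0$. Use shape fields compactly supported in $G_0$; the map $A\mapsto wA$ is a bijection of this class. The sections $\mathcal D(w,A)-\mathcal D(w,0)$ form a linear subspace of $L^1$.

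By Hahn–Banach, the infimum over this class equals the supremum of $\int\langle\mathcal D(w,0),Y\rangle\,d\omega$ over sections with $\|Y\|_\infty\le1$ that annihilate the subspace.

Fix such a $Y$. In local orthonormal trivializations, test (4.1) with products of a function of $x$ and a member of a countable dense set of fields on the fibre. This shows that $Y(x,\cdot)$ satisfies the hypothesis of Lemma 4.2 for almost every $x$. Hence $Y=P_SX(x)$, with $X$ measurable and $|X|\le1$.

By (4.2), $\delta(w\omega)$ is represented by the smooth vector field $-\int\mathcal D(w,0)\,dS$, whose $L^1$ norm is thus $|\delta(w\omega)|$. This bounds the supremum. ∎

## 5. Constructing minimal submanifolds

Fix a shape field $A$. Following Maharam's construction in ergodic theory [M], we add a variable to make the flows preserve volume:
$$\mathcal S=\mathcal F\times(0,\infty),\qquad\hat\omega=\omega\times d\lambda,\qquad\hat Z_i=Z_i-(\operatorname{div}_\omega Z_i)\,\lambda\partial_\lambda.$$
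The flows $\Phi_i^s$ of the $\hat Z_i$ are complete and preserve $\hat\omega$. Write $\hat Zu=(\hat Z_1u,\dots,\hat Z_ku)\in\mathbb R^k$.

**Proposition 5.1.** *Let $0\le u\in C_c^\infty(\mathcal S)$ be supported over $\operatorname{int}N$, and let $V_u$ be the projection of $u\hat\omega$ to $G$. Then $(V_u,\int|\hat Zu|\,d\hat\omega)$ is attainable.*

The proof occupies this section. Let $r>0$ be small, and put $\rho_0=r^{3/2}$. Constants may depend on $\bar N$, $A$ and $u$, but not on $r$ or on the number of cubes.

### Step 1. Cube complexes and patching

Let $Q=[-\frac12,\frac12]^k$, and let $b_1,\dots,b_k$ be the standard basis. Let $\Sigma\subset\mathbb R^k$ consist of the points with at least two coordinates in $\frac12+\mathbb Z$. Put $\rho=\operatorname{dist}(\cdot,\Sigma)$, so that $\rho<1$.

Given a finite set $I$ and permutations $\sigma_1,\dots,\sigma_k$ of $I$, form $W$ from $I\times(Q\setminus\Sigma)$ by identifying $(p,t)$ with $(\sigma_ip,t-b_i)$ when $t_i=\frac12$. The permutations need not commute. The flat manifold $W$ is a finite cover of $(\mathbb R^k\setminus\Sigma)/\mathbb Z^k$. The function $\rho$, the coordinate derivatives $D$ and the Laplacian $\Delta$ are defined on $W$.

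Take a periodic Whitney regularized distance $\tilde\rho$, with $\rho/C\le\tilde\rho\le\rho/2$ and $|D^l\tilde\rho|\le C_l\rho^{1-l}$. Let $\eta(t)$ be the value at $t$ of the mollification of $1_Q$ at scale $\tilde\rho(t)$. Then
$$\eta\ge0,\qquad\sum_{n\in\mathbb Z^k}\eta(t-n)=1,\qquad|D^l\eta|\le C_l\rho^{-l}.$$
Also $\eta(t)=0$ when $\operatorname{dist}(t,Q)>\rho(t)/2$.

If two coordinates of $t$ have absolute value at least $\frac12$, then $\operatorname{dist}(t,Q)\ge\rho(t)$. So near a point of $Q\setminus\Sigma$, only the terms $n=0,\pm b_i$ occur in the sum. Near the open face $t_i=\frac12$, only $n=0,b_i$ occur.

Consequently, smooth functions $h_p$ on $[-2,2]^k$, indexed by $p\in I$, have a smooth *patching* $h$ on $W$, given by
$$h(p,t)=h_p(t)+\sum_{i,\pm}\eta(t\mp b_i)\big[h_{\sigma_i^{\pm1}p}(t\mp b_i)-h_p(t)\big].\tag{5.1}$$
At each point it is a convex combination of values of the $h_p$.

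### Step 2. Labelling the cubes

Fix a complete Riemannian metric on $\mathcal S$, and let $\mathcal K_j$ be the closed $j$-neighbourhood of $\operatorname{spt}u$. Partition $\mathcal K_3$ into finitely many nonempty Borel sets $C_\alpha$, $\alpha\ge1$, of diameter at most $r^3$. Let $C_0=\mathcal S\setminus\mathcal K_3$.

Consider the numbers $\mu_\alpha=\hat\omega(C_\alpha)$ for $\alpha\ge1$, and $\mu_i(\alpha,\beta)=\hat\omega(C_\alpha\cap\Phi_i^{-r}C_\beta)$ for $(\alpha,\beta)\ne(0,0)$. Invariance of $\hat\omega$ gives
$$\mu_\alpha=\sum_{\beta\ge0}\mu_i(\alpha,\beta)=\sum_{\beta\ge0}\mu_i(\beta,\alpha)\qquad(\alpha\ge1).$$
This linear system has integer coefficients. We may therefore replace these numbers by a nonnegative rational solution with the same zero entries, changing the $\mu_\alpha$ by a total of at most $r$. Let $n_r$ be a common denominator.

Let $I$ have $n_r\mu_\alpha$ elements of type $\alpha$, and give each such element $p$ a label $\zeta_p\in C_\alpha$. For each $i$, the system provides a partial bijection of $I$ sending $n_r\mu_i(\alpha,\beta)$ elements of type $\alpha$ to elements of type $\beta$, for all $\alpha,\beta\ge1$. Extend it arbitrarily to a permutation $\sigma_i$, and form $W$. By construction,
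$$n_r^{-1}\sum_{p\in I}\delta_{\zeta_p}\to\hat\omega|_{\mathcal K_3}\qquad(r\to0).\tag{5.2}$$

Call the cube $p$ *good* if $\zeta_p\in\mathcal K_2$. For small $r$, its type $\alpha$ satisfies $\mu_i(\alpha,0)=\mu_i(0,\alpha)=0$. All its neighbours therefore come from the partial bijections, and
$$\operatorname{dist}\big(\zeta_{\sigma_i^{\pm1}p},\Phi_i^{\pm r}\zeta_p\big)\le Cr^3.\tag{5.3}$$
In particular, for small $r$, every cube within a fixed number of steps of a cube labelled in $\mathcal K_1$ is good.

### Step 3. An approximate solution

For $\zeta=(x,e,\lambda)$ and $s\in\mathbb R^k$, set
$$f(\zeta,s)=\exp_x\Big(\sum s_je_j+\tfrac12\sum s_js_lA(e_j,e_l)\Big),\qquad f_p(t)=f(\zeta_p,rt).$$
The maps $f(\Phi_i^\tau\zeta,s)$ and $f(\zeta,s+\tau b_i)$ have the same $2$-jet at $(\tau,s)=0$. Indeed, both have first derivatives $e_i$ and $e_j$. Both have covariant second derivatives $A(e_i,e_i)$, $A(e_i,e_j)$ and $A(e_j,e_l)$ in the variables $\tau\tau$, $\tau s_j$ and $s_js_l$, respectively.

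By Taylor's theorem and (5.3), the brackets in (5.1) for the maps $f_p$ are $O(r^3)$ in $C^3$ on good cubes. So on good cubes their patching $\Psi_0:W\to\mathbb R^L$ satisfies
$$|D^l(\Psi_0-f_p)|\le Cr^3\rho^{-l}\qquad(0\le l\le3).\tag{5.4}$$

Let $\pi$ be the nearest-point retraction onto $\bar N$, and let $\Pi(x)$ be the projection onto $T_x\bar N$. For a map $\Psi$ such that $J(\Psi)=(\Psi,D\Psi/r)$ is close to $\mathcal F$, put
$$F=\pi\circ\Psi,\qquad\gamma_{ij}=r^{-2}\langle\partial_iF,\partial_jF\rangle,\qquad\mathcal M(\Psi)=\gamma^{ij}\,\Pi(F)\,\partial_{ij}F.$$
Then $F$ is an immersion, and the component of $\mathcal M(\Psi)$ normal to $F$ is $r^2H$. By the chain rule,
$$\mathcal M(\Psi)=a^{ij}(J(\Psi))\,\partial_{ij}\Psi+r^2a^0(J(\Psi)).\tag{5.5}$$
The coefficients are smooth near $\mathcal F$ and independent of $r$. On $\mathcal F$ we have $a^{ij}=\delta^{ij}\Pi$.

For $\zeta_p=(x_p,e_p,\lambda_p)$, we have $J(f_p)=(x_p,e_p)+O(r)$ and $|D^lf_p|\le Cr^l$. Furthermore, $r^{-2}\mathcal M(f_p)(t)$ is a smooth function of $(\zeta_p,rt)$. At $t=0$ it equals $\operatorname{tr}A=0$. Thus $\mathcal M(f_p)=O(r^3)$ in $C^1$.

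Combining these facts with (5.4) and (5.5), we obtain on the part $\rho\ge\rho_0$ of each good cube
$$\begin{aligned}
|J(\Psi_0)-(x_p,e_p)|+\rho|DJ(\Psi_0)|&\le Cr^{1/2},\\
\rho^2|D^2\Psi_0|+\rho^3|D^3\Psi_0|&\le C(r^2\rho^2+r^3),\\
\rho^2|\mathcal M(\Psi_0)|+\rho^3|D\mathcal M(\Psi_0)|&\le Cr^3.
\end{aligned}\tag{5.6}$$

### Step 4. The linear estimate

Choose a compact smooth domain $\Omega\subset W$ with
$$\{\rho\ge\rho_0\}\subset\operatorname{int}\Omega,\qquad\Omega\subset\{\rho>\rho_0/2\}.$$
For $y\in W$, let $|h|_{l,y}$ be the $C^{l,1/2}$ norm of $s\mapsto h(y+\rho(y)s)$ on $|s|\le\frac14$. For $\mathbb R^L$-valued functions define
$$\|v\|=\sup_\Omega|v|+\sup_{\rho(y)\ge2\rho_0}|v|_{2,y},\qquad\|h\|'=\sup_{y\in W}\rho(y)^2|h|_{0,y}.$$

Let $h$ be supported in $\{\rho\ge4\rho_0\}$. Let $v=\Delta^{-1}h$ solve $\Delta v=h$ in $\Omega$ with $v=0$ on $\partial\Omega$. This problem is uniquely solvable, since $W$ has no compact component. We claim that
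$$\|\Delta^{-1}h\|\le Cr^{-1/8}\|h\|'.\tag{5.7}$$

Put $\beta=(\rho_0/2)^{-1/12}-\rho^{-1/12}$, which is positive on $\Omega$. Suppose that $h\neq0$ and that, for some unit vector $a$, the function $a\cdot v-144\|h\|'\beta$ has a positive maximum. It is attained at an interior point $y$.

Near $y$, replace $\rho$ by the distance $\bar\rho$ to a nearest $(k-2)$-plane of $\Sigma$. Since $\bar\rho\ge\rho$ with equality at $y$, the modified function still has a local maximum at $y$. But $\Delta\bar\rho^{-1/12}=\frac1{144}\bar\rho^{-2-1/12}$, so its Laplacian at $y$ is at least
$$\|h\|'\rho^{-2}(\rho^{-1/12}-1)>0.$$
This is a contradiction. Hence $\sup|v|\le C\rho_0^{-1/12}\|h\|'=Cr^{-1/8}\|h\|'$. Interior Schauder estimates on balls of radius $\rho(y)/2$ now give (5.7). No estimate on the geometry of $\partial\Omega$ is needed.

### Step 5. An exact solution

Let $\chi_1$ be a smooth cutoff that vanishes for $\rho\le4\rho_0$, equals $1$ for $\rho\ge5\rho_0$, and satisfies $|D\chi_1|\le C/\rho_0$. Let $\chi_2$ be the patching of the constants $1_{\mathcal K_1}(\zeta_p)$. Put $\chi=\chi_1\chi_2$. Then $|\chi|_{0,y}\le C$. By Step 2, (5.6) holds on every ball $B(y,\rho(y)/4)$ that meets $\operatorname{spt}\chi$.

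For $\|v\|\le r^{11/4}$, write $J_v=J(\Psi_0+v)$ and $F_v=\pi(\Psi_0+v)$. On each of these balls, with $\rho=\rho(y)$ and $y$ in cube $p$,
$$|J_v-J_{v'}|_{0,y}\le\frac{C\|v-v'\|}{r\rho},\qquad|J_v-(x_p,e_p)|_{0,y}\le Cr^{1/4}.\tag{5.8}$$
We may therefore define there
$$\mathcal E(v)=\mathcal M(\Psi_0+v)+(\mathrm{Id}-\Pi(F_v))\Delta v.$$
The first summand is tangent to $\bar N$ and the second is normal. So $\mathcal E(v)=0$ implies $\mathcal M(\Psi_0+v)=0$.

By (5.5), $\mathcal E(v)=\Delta v+\mathcal N(v)$, where
$$\mathcal N(v)=a^{ij}(J_v)\partial_{ij}\Psi_0+r^2a^0(J_v)+c^{ij}(J_v)\partial_{ij}v.$$
The smooth coefficients $c^{ij}=a^{ij}-\delta^{ij}\Pi\circ\pi$ vanish on $\mathcal F$. For $\|v\|,\|v'\|\le r^{11/4}$, estimates (5.6) and (5.8) give
$$\rho^2|\mathcal N(v)-\mathcal N(v')|_{0,y}\le C\Big(\frac{r^2\rho^2+r^3+r^{11/4}}{r\rho}+r^{1/4}\Big)\|v-v'\|\le Cr^{1/4}\|v-v'\|.$$
Also $\mathcal N(0)=\mathcal M(\Psi_0)$, so $\|\chi\mathcal N(0)\|'\le Cr^3$.

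By (5.7), the map $v\mapsto-\Delta^{-1}(\chi\mathcal N(v))$ has Lipschitz constant at most $Cr^{1/8}$. It sends $0$ to an element of norm at most $Cr^{23/8}$. For small $r$ it is thus a contraction of the complete metric space $\{v\in C^0(\Omega,\mathbb R^L):\|v\|\le r^{11/4}\}$.

Let $v$ be its fixed point and put $F=F_v$. On $W'=\operatorname{int}\{\chi=1\}$ we have $\mathcal M(\Psi_0+v)=0$, that is,
$$\gamma^{ij}\partial_{ij}F=\gamma^{ij}\,\mathrm{II}_{\bar N}(\partial_iF,\partial_jF).$$
Schauder regularity shows that $F$ is smooth there. Hence $F:W'\to\bar N$ is a minimal immersion. By (5.8), on cube $p$,
$$(F,DF/r)=(x_p,e_p)+O(r^{1/4}).\tag{5.9}$$

### Step 6. The weight

Put $U(\zeta,s)=u(\Phi_1^{s_1}\cdots\Phi_k^{s_k}\zeta)$, and let $\tilde u\ge0$ be the patching of the functions $U(\zeta_p,rt)$. The functions $U(\Phi_i^\tau\zeta,s)$ and $U(\zeta,s+\tau b_i)$ have the same $1$-jet at $(\tau,s)=0$. As in Step 3, on good cubes this gives
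$$\tilde u=u(\zeta_p)+O(r),\qquad D\tilde u=r\hat Zu(\zeta_p)+O(r^2/\rho).$$
By (5.3), $\tilde u$ vanishes on cube $p$ unless $\zeta_p$ lies within $O(r)$ of $\operatorname{spt}u$. In particular, $\chi_2=1$ near $\operatorname{spt}\tilde u$.

Let $\chi_3$ be a smooth cutoff that vanishes for $\rho\le6\rho_0$, equals $1$ for $\rho\ge7\rho_0$, and satisfies $|D\chi_3|\le C/\rho_0$. Then $u_r=\chi_3\tilde u$ belongs to $C_c^\infty(W')$. For small $r$, $F$ maps its support into $\operatorname{int}N$.

Since $\Sigma$ has codimension two, $\int_Q\rho^{-1}<\infty$ and $|Q\cap\{\rho\le7\rho_0\}|\le C\rho_0^2$. So on each cube
$$\int_Q|Du_r|\,dt\le r|\hat Zu(\zeta_p)|+Cr^2+C\rho_0=r\big(|\hat Zu(\zeta_p)|+O(r^{1/2})\big).$$

By (5.9), in the metric induced by $F$, cube $p$ contributes at most $r^k(|\hat Zu(\zeta_p)|+o(1))$ to $\int|\nabla u_r|$. For $\psi\in C(G)$, its contribution to the integral of $\psi$ against the $u_r$-weighted varifold is
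$$r^k\big(u(\zeta_p)\,\psi(x_p,\operatorname{span}e_p)+o(1)\big).$$
The errors are uniform in $p$, and $|I|/n_r$ is bounded.

Apply Lemma 2.1, multiply the resulting pair by $(n_rr^k)^{-1}$, and let $r\to0$ using (5.2). This proves Proposition 5.1. ∎

## 6. Proof of Theorem B

Let $w$ be as in Lemma 3.1, and let $A$ be a shape field. Choose a smooth, nonincreasing, compactly supported function $\alpha$ on $[0,\infty)$ with $\int\alpha=1$. Integration by parts gives $\int s|\alpha'(s)|\,ds=1$. Choose a smooth nondecreasing $\beta$ that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Define
$$u_\varepsilon=\alpha(\lambda/w)\,\beta(\lambda/\varepsilon)$$
where $w>0$, and $u_\varepsilon=0$ elsewhere. On its support $\varepsilon\le\lambda\le Cw$, so $u_\varepsilon\in C_c^\infty(\mathcal S)$.

As $\varepsilon\to0$, we have $\int u_\varepsilon\,d\lambda\to w$ uniformly, so $V_{u_\varepsilon}\to w\omega$. Moreover,
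$$\hat Z_i(\lambda/w)=-\lambda w^{-2}\operatorname{div}_\omega(wZ_i).$$
Substituting $s=\lambda/w$ gives
$$\int|\hat Zu_\varepsilon|\,d\lambda\le|\mathcal D(w,A)|\int s|\alpha'(s)|\,ds+C\int\frac\lambda\varepsilon\beta'\Big(\frac\lambda\varepsilon\Big)d\lambda\le|\mathcal D(w,A)|+C\varepsilon.$$

By Proposition 5.1, $(w\omega,\int|\mathcal D(w,A)|\,d\omega)$ is attainable. By Proposition 4.1, so is $(w\omega,|\delta(w\omega)|)$. By Lemma 3.1, so is $(V,|\delta V|)$. ∎

## 7. Proof of Theorem C

As in [BR], we force every stationary varifold onto a uniquely ergodic foliation of a torus. Bangert and Röttgen do this with a convex function, so their torus lies in a level sphere. We instead use a vector field $Y$ along which the metric is nondecreasing. It need not be a gradient, and this saves one dimension.

### Step 1. A three-dimensional model

Use coordinates $(x,t,\psi)\in[-2,2]^2\times\mathbb R/\ell\mathbb Z$, with dual momenta $(p,\sigma,q)$. The period $\ell$ is chosen below. Put $a=1-x^2$ and
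$$\begin{aligned}
H_0&=\tfrac12\big(p^2+q^2+(\sigma-xq)^2\big),\\
H_1&=\int_0^t\big[(p-\tau q)^2+(\tau^2-a)^2q^2+\sigma^2\big]d\tau-\Big(\frac a3+\frac{8a^2}{15}\Big)pq-x\Big(\frac23-\frac{8a}{15}\Big)p\sigma.
\end{aligned}$$
For small $\varepsilon>0$, the function $\mathcal H=H_0-\varepsilon H_1$ is a positive definite quadratic form in the momenta. It is therefore the geodesic Hamiltonian of a Riemannian metric $g_0$. We have
$$\partial_t\mathcal H=-\varepsilon\big[(p-tq)^2+(x^2+t^2-1)^2q^2+\sigma^2\big].\tag{7.1}$$

Consider the torus
$$\Gamma=\{x^2+t^2=1,\ p=t,\ \sigma=0,\ q=1\}$$
in the cotangent bundle. It projects diffeomorphically onto $T=\{x^2+t^2=1\}$. On $\Gamma$ we have $a=t^2$. Writing $\mu=t(\frac23-\frac8{15}t^2)$, we find there
$$\begin{aligned}
\partial_pH_1&=t^2-\tfrac13t^2-\tfrac8{15}t^4=\mu t,\\
\partial_xH_1&=-2x\big(\tfrac43t^3-\tfrac13t-\tfrac{16}{15}t^3\big)=\mu x,\\
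\partial_\sigma H_1&=-\mu x,\qquad\partial_tH_1=0.
\end{aligned}$$
Hamilton's equations on $\Gamma$ are thus
$$\dot x=(1-\varepsilon\mu)t,\qquad\dot t=\dot p=-(1-\varepsilon\mu)x,\qquad\dot\sigma=\dot q=0,\qquad\dot\psi=1+x^2+O(\varepsilon).$$
So $\Gamma$ is invariant, and $T$ is foliated by geodesics.

For small $\varepsilon$, the motion of $(x,t)$ is periodic. During one period $\psi$ increases by some $\psi_0>0$ independent of $\ell$. Choose $\ell$ with $\psi_0/\ell$ irrational. Use time as the coordinate on the circle $x^2+t^2=1$, and subtract a periodic function of it from $\psi$. In these coordinates the flow on $T$ is an irrational linear flow. It has a unique invariant probability measure, which is smooth.

Finally, $(\partial_tg_0)(v,v)=-2(\partial_t\mathcal H)(v^\flat)$. By (7.1), $\partial_tg_0$ is positive definite off $T$. On $T$ it is positive semidefinite, and its null space is the tangent line to the geodesic foliation.

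### Step 2. Extension to a ball

Let $\mathbb T^{k-1}$ be a flat torus, and let $z$ range over the open unit ball $B\subset\mathbb R^{m-k-2}$. Factors of dimension zero are points. The $k$-torus embeds as a two-sided hypersurface in $\mathbb R^{k+1}$. Therefore
$$U=(-2,2)_x\times(\mathbb R/\ell\mathbb Z)\times\mathbb T^{k-1}\times B$$
embeds as an open subset of $S^{m-1}$.

Identify $\mathbb R^m\setminus\{0\}$ with $S^{m-1}\times\mathbb R$ using $t=\log|y|$. The radial field $Y(y)=y$ becomes $\partial_t$, and the Euclidean metric $g_e$ satisfies $\partial_tg_e=2g_e$.

On $U\times[-2,2]$ put
$$g_1=g_0+g_{\mathbb T^{k-1}}+e^t|dz|^2.$$
The set $\{z=0\}$ is totally geodesic, being the fixed set of the isometry $z\mapsto-z$. The $(k+1)$-torus $\mathbf T=T\times\mathbb T^{k-1}\times\{0\}$ is therefore foliated by flat, totally geodesic $k$-dimensional leaves. Each leaf is the product of a geodesic in $T$ with $\mathbb T^{k-1}$.

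Choose $\chi\in C_c^\infty(U,[0,1])$ with $\{\chi=1\}=\{|x|\le1,\ z=0\}$. On $S^{m-1}\times[-2,2]$ put $g_2=\chi g_1+(1-\chi)g_e$. Choose $\Lambda$ with $\Lambda^{-1}g_e\le g_2\le\Lambda g_e$.

Let $\beta_+(t)$ be smooth and nondecreasing, equal to $0$ for $t\le\frac32$ and to $1$ for $t\ge\frac74$. Let $\beta_-(t)=\beta_+(-t)$. Then
$$g=\beta_-\Lambda^{-1}g_e+(1-\beta_--\beta_+)g_2+\beta_+\Lambda g_e$$
is a smooth metric on $\mathbb R^m$. The ball $N=\{|y|\le e^3\}$ has strictly convex boundary. Along $\mathbf T$ we have $\chi=1$ and $d\chi=0$, so $g$ and $g_1$ have the same $1$-jet there. The leaves thus remain totally geodesic.

In the Lie derivative $\mathcal L_Yg$, the terms containing derivatives of the cutoffs are
$$\beta_-'(\Lambda^{-1}g_e-g_2)+\beta_+'(\Lambda g_e-g_2)\ge0.$$
Hence $\mathcal L_Yg$ is positive definite except possibly where $\beta_\pm=0$ and $\chi=1$. There it equals $\partial_tg_0+e^t|dz|^2$. By Step 1, $\mathcal L_Yg\ge0$ everywhere. Its null space has dimension at most $k-1$ off $\mathbf T$, and equals the tangent $k$-plane $S(y)$ of the leaf at each $y\in\mathbf T$.

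### Step 3. Stationary varifolds

If $V$ is a stationary $k$-varifold in $N$, then
$$0=\delta V(Y)=\tfrac12\int\operatorname{tr}_S(\mathcal L_Yg)\,dV.$$
So $V$ is the lift, under $y\mapsto(y,S(y))$, of a measure $\nu$ on $\mathbf T$.

Let $E_1$ be the unit field along the geodesic foliation, and let $E_2,\dots,E_k$ be parallel orthonormal fields on $\mathbb T^{k-1}$. Since $\nabla_{E_j}E_j=0$, every such lift satisfies
$$\delta V(X)=\int\sum_jE_j\langle X,E_j\rangle\,d\nu.$$
The functions $\langle X,E_j\rangle$ can be prescribed arbitrarily on $\mathbf T$. Thus the lift is stationary exactly when $\nu$ is invariant under the flows of all the $E_j$.

By Step 1 and uniqueness of Haar measure on $\mathbb T^{k-1}$, there is exactly one such probability measure, and it is smooth on $\mathbf T$. It vanishes on every countably $k$-rectifiable set, so its lift is not rectifiable. ∎
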